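# The blocks of the category of weight modules over a semisimple Lie algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe every block of the category of weight modules, and of generalized weight modules, with finite multiplicities over a complex semisimple Lie algebra. The central character and the support are arbitrary. Each block is the category of nilpotent modules over a graded algebra constructed from Soergel bimodules and the non-integral roots. As an application we give a quiver with relations for bounded $\mathfrak{sl}_N$-modules with regular integral central character, the case left open by Grantcharov and Serganova.

## 1. Introduction

Let $\mathfrak g$ be a complex semisimple Lie algebra with Cartan subalgebra $\mathfrak h$, roots $\Delta$, root vectors $e_\alpha$, root lattice $Q$ and Weyl group $W$. Let $\mathcal{GW}$ be the category of finite length $\mathfrak g$-modules that are direct sums of finite-dimensional generalized weight spaces. Let $\mathcal W$ be the subcategory on which $\mathfrak h$ acts semisimply. A module is *bounded* if its multiplicities are bounded.

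Fernando [F] and Mathieu [M] classified the simple objects. The following was known about the categories themselves.

* Soergel [So1] described the subcategory $\mathcal O$ attached to one Borel subalgebra.
* Cuspidal blocks were described in [GS2, MS1, MS2], and bounded $\mathfrak{sp}_{2n}$-modules in [GS1].
* Grantcharov and Serganova [GS3] described bounded $\mathfrak{sl}_N$-modules with non-integral or singular central character. They left the regular integral case open.
* In type A, the larger category of Gelfand–Tsetlin modules is governed by KLRW algebras [KTWWY].
* For trivial central character and support in $Q$, Boixeda Alvarez and Morton-Ferguson [BM] realized the category by perverse sheaves. They proved that a derived version is Koszul dual to the Kazhdan–Laumon category $\mathcal O$.

We determine the abelian categories $\mathcal{GW}$ and $\mathcal W$ in all types, with no boundedness, integrality or regularity assumption. We do not address Koszulity.

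### 1.1. The algebras

Fix positive roots $\Delta^+$, with Borel subalgebra $\mathfrak b$ and half-sum $\rho$. Identify $u\in W$ with a Weyl chamber, and put $\mathfrak b_u=u\mathfrak b$.

Let $\lambda\in\mathfrak h^*$ be antidominant: $\langle\lambda,\alpha^\vee\rangle\notin\mathbb Z_{>0}$ for $\alpha>0$. Let $\Delta_\lambda$ be its integral root system and $W_\lambda$ the corresponding Coxeter group, with length $\ell_\lambda$. Let $W^0\subset W_\lambda$ be the stabilizer of $\lambda$. Define $\bar u\in W_\lambda$ by $\bar u\Delta_\lambda^+=\Delta_\lambda\cap u\Delta^+$.

For $w\in W_\lambda$, let $L(u,w)$ be the simple module of $\mathfrak b_u$-highest weight $\bar uw\lambda-u\rho$. Let $\mathcal{GW}_\lambda$ be the Serre subcategory generated by all these modules. A simple module *belongs to $u$* if it is a $\mathfrak b_u$-highest weight module. Every such module lies in some $\mathcal{GW}_\lambda$.

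Put $R=S(\mathfrak h^*)$, with $\mathfrak h^*$ in degree 2. Let $B_w$ be the self-dual indecomposable Soergel bimodules of $W_\lambda$. Let $R_x$ be $R$ with right action twisted by $x$. Juxtaposition denotes $\otimes_R$. Define:

* $d(u,u')$, the number of non-integral root hyperplanes separating $u$ and $u'$;
* $c(u,u',u'')\in R$, the product of the positive non-integral roots whose hyperplanes separate $u'$ from both $u$ and $u''$.

Let $E$ be the graded category with objects $(u,w)\in W\times W_\lambda$ and
$$E_n\big((u,w),(u',w')\big)=\operatorname{Hom}^{\,n-d(u,u')}_{R\otimes R}(R_{\bar u}B_w,\;R_{\bar u'}B_{w'}),\qquad g\cdot f=c(u,u',u'')\,g\circ f .$$
Let $I$ be the set of objects up to degree zero isomorphism. We shall see that $E_{<0}=0$ and $E_0(i,j)=\delta_{ij}\mathbb C$ for $i,j\in I$.

The degree two part $V=\mathfrak h^*\oplus\mathfrak h^*$ of $R\otimes R$ maps to each $E_2(i,i)$. Put $S=S(V^*)=S'\otimes S''$, where $S'$ and $S''$ are copies of $S(\mathfrak h)$ generated in degree 2. Let $\mathsf Q$ be the quiver with vertex set $I$ and arrow spaces $E_1(i,j)^*$, in degree 1. Define
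$$A=(S\otimes\mathbb C\mathsf Q)\Big/\Big(\operatorname{mult}^*(\xi)-\delta_{ij}\,\xi|_V\,1_i\ :\ \xi\in E_2(i,j)^*\Big),\tag{1}$$
where $\operatorname{mult}:E_1\otimes E_1\to E_2$ is composition.

Finally, let $I^0$ consist of the $(u,w)$ with $w$ minimal in $wW^0$, and put $C=1_{I^0}A1_{I^0}$. Let $A_\lambda\subset C$ be the subalgebra generated by
$$C_0,\qquad C_1,\qquad 1_jC_21_i\ \ (i\ne j),\qquad S'\otimes (S'')^{W^0}.$$
For regular $\lambda$ we have $A_\lambda=A$. A module over a graded algebra is *nilpotent* if it is finite-dimensional and killed by all elements of large degree.

### 1.2. Results

**Theorem A.** *The category $\mathcal{GW}_\lambda$ is a block of $\mathcal{GW}$. It is equivalent to the category of nilpotent $A_\lambda$-modules, with the vertex $(u,w)\in I^0$ corresponding to $L(u,w)$. Weight modules correspond to modules killed by $S'_{>0}$.*

For a set $\Sigma$ of commuting roots, write $M_\Sigma$ for the Ore localization of $M$ at the $e_\alpha$, $\alpha\in\Sigma$. For $t\in\mathbb C^\Sigma$, write $M_\Sigma^t$ for Mathieu's twist by conjugation with $\prod e_\alpha^{t_\alpha}$.

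The roots acting bijectively, together with their negatives, on a simple $L\in\mathcal W$ define a Levi subalgebra $\mathfrak l$. One has $L\cong(L_0)^t_\Sigma$, where $\Sigma$ is a basis of the root lattice of $\mathfrak l$ and $L_0$ is simple in some $\mathcal{GW}_\lambda$ (see §2). Define two subsets of $I^0$.

* $I_{\rm tor}$ consists of the simples on which some $e_\alpha$, $\alpha\in\Sigma$, is locally nilpotent.
* $I_\Sigma$ consists of the other simples that can be written as $L(u,w)$ with $\mathfrak l$ standard for $\mathfrak b_u$, and with the highest vector generating a bounded $\mathfrak l$-module.

Both sets can be read off from highest weights; the bounded highest weights are listed in [M, §§8–9].

**Theorem B.** *The block of $L$ in $\mathcal{GW}$ is equivalent to the block containing $L_0$ of the category of nilpotent modules over*
$$1_{I_\Sigma}\big(A_\lambda/\langle 1_i: i\notin I_{\rm tor}\cup I_\Sigma\rangle\big)1_{I_\Sigma}.$$
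*Weight modules again correspond to modules killed by $S'_{>0}$.*

**Corollary C.**

1. *For a given $\mathfrak g$, there are only finitely many blocks up to equivalence.*
2. *$\mathcal{GW}_\lambda$ depends only on the Coxeter group $W$ and its subgroups $W^0\subset W_\lambda$. In particular, the blocks of the trivial modules of $\mathfrak{so}_{2n+1}$ and $\mathfrak{sp}_{2n}$ are equivalent.*
3. *Let $\lambda$ be regular. Then $\mathcal W\cap\mathcal{GW}_\lambda$ is governed by a quadratic algebra. The dimension of $\operatorname{Ext}^1_{\mathcal W}$ is the Kazhdan–Lusztig number $\mu(w,w')$ for a pair $L(u,w),L(u,w')$. It is $1$ for a pair $L(u,w),L(u',w)$ with $u,u'$ adjacent across a non-integral wall. It is $0$ for all other pairs.*

Theorem D in §6 solves the problem of [GS3].

We use the realization of weight modules by translates of Schubert varieties, as in [BM], and obtain gradings from weights, as in [BGS]. Relation (1) has the shape of the deformations in [BLPPW]. Two obstacles arise: the natural Ext algebra is not pure, and irrational monodromy has no Frobenius. They are removed in §4.

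## 2. Reduction to highest weight modules

Each root vector acts on a simple $L$ either injectively or locally nilpotently. Let $\Delta(L)$ be the set of $\alpha$ for which both $e_{\pm\alpha}$ act injectively, hence bijectively. We use the following results of [F, M].

* $\Delta(L)$ is the root system of a Levi subalgebra $\mathfrak l$. For some parabolic $\mathfrak l+\mathfrak u$, the $\mathfrak l$-module $L^{\mathfrak u}$ is simple. In particular, $L$ belongs to a chamber if and only if $\Delta(L)=\emptyset$.
* $L^{\mathfrak u}\cong (L')^t_\Sigma$, with $L'$ a bounded simple highest weight $\mathfrak l$-module and $\Sigma$ a commuting basis of the root lattice of $\mathfrak l$.
* Only finitely many simples have a given central character and support in a given $Q$-coset.

By the last fact, a module with finite multiplicities, a generalized central character and support in one coset has finite length.

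Choose $\eta$ central in $\mathfrak l$ with positive integer eigenvalues on $\mathfrak u$. Then $L^{\mathfrak u}$ is the top $\eta$-eigenspace of $L$, and twisting does not change the action of $\eta$. A simple submodule $L_0\subset L^{-t}$ satisfies $(L_0)_\Sigma=L^{-t}$. Its top eigenspace is a simple submodule of $L'_\Sigma$, hence equals $L'$. So $L_0$ is a highest weight module, as asserted in §1.2.

We also use an observation about adjacent chambers $u,u'$. Let $f$ be the root vector in $\mathfrak b_{u'}\setminus\mathfrak b_u$, and let $\eta$ define the parabolic $\mathfrak b_u+\mathfrak b_{u'}$.

$(*)$ *A simple module on which $\eta$ is bounded above and $f$ is locally nilpotent belongs to $u'$.*

Indeed, its top $\eta$-eigenspace contains a weight vector killed by $f$.

**Lemma 2.1.** *The set $\Delta(L)$ is constant on blocks, and $\mathcal{GW}_\lambda$ is a block.*

*Proof.* Suppose $e_\alpha$ is bijective on $L$ and locally nilpotent on $L'$. Localization at $e_\alpha$ splits any sequence $0\to L\to M\to L'\to0$. Restricted duality preserves $\Delta(\cdot)$, so $\Delta(L)\neq\Delta(L')$ excludes extensions in both directions.

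Since $W\lambda\cap(\lambda+Q)=W_\lambda\lambda$, it follows that $\mathcal{GW}_\lambda$ is a sum of blocks. For fixed $u$, the $L(u,w)$ lie in one block of $\mathcal O$. For adjacent $u,u'$, the localization of the simple Verma module $L(u,1)$ at $f$ is indecomposable of finite length. By $(*)$ it has a composition factor belonging to $u'$. ∎

**Lemma 2.2.** *If $L,L'\in\mathcal{GW}_\lambda$ are simple and $\operatorname{Ext}^1(L,L')\ne0$, then they belong to equal or adjacent chambers.*

*Proof.* Choose chambers $u,u'$ for $L,L'$ at minimal distance, and suppose $u\neq u'$. Let $u''$ be adjacent to $u'$ and closer to $u$. The root vector $f\in\mathfrak b_{u''}\setminus\mathfrak b_{u'}$ is locally nilpotent on $L$. By $(*)$ and minimality, it is injective on $L'$. A nonsplit extension therefore embeds in $L'[f^{-1}]$. By $(*)$, $L$ belongs to $u''$. ∎

*Proof of Theorem B, assuming Theorem A.* Let $\mathcal{GW}^\Sigma$ be the category of modules in $\mathcal{GW}$ on which all $e_\alpha$, $\alpha\in\Sigma$, are bijective. By Lemma 2.1, the block $\mathcal C$ of $L$ is a block of $\mathcal{GW}^\Sigma$. Twisting by $-t$ identifies it with the block $\mathcal C'$ of $(L_0)_\Sigma$. The block decomposition of $\mathcal{GW}$ restricts to a decomposition of $\mathcal{GW}^\Sigma$, so $\mathcal C'\subset\mathcal{GW}_\lambda$.

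Each simple object of $\mathcal C'$ is therefore $(L_i)_\Sigma$ for some $i\in I^0$. The corresponding simple of $\mathcal C$ has Levi subalgebra $\mathfrak l$. As above, $L_i$ then has a top eigenspace which is a simple $\mathfrak l$-module. This module is bounded, because $\Sigma$ spans the root lattice of $\mathfrak l$. It is a highest weight module, because $\Delta(L_i)=\emptyset$. Thus $i\in I_\Sigma$.

Conversely, let $i\in I_\Sigma$. By the PBW theorem, each eigenspace of the centre of $\mathfrak l$ on $L_i$ is bounded. So $(L_i)_\Sigma$ has finite multiplicities and finite length. Its socle is $L_i$, and its other factors lie in $I_{\rm tor}$.

On the Serre subcategory generated by $I_{\rm tor}\cup I_\Sigma$, localization is thus exact with a fully faithful right adjoint. It identifies the quotient by $I_{\rm tor}$ with the Serre subcategory of $\mathcal{GW}^\Sigma$ generated by the $(L_i)_\Sigma$, $i\in I_\Sigma$. This category has $\mathcal C'$ as a block, and it is governed by the stated algebra. All these functors preserve the nilpotent part of the $\mathfrak h$-action. ∎

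## 3. The equivariant Ext algebra

Let $G$ be the adjoint group, with Borel subgroup $TU$. Put $Y=G/U$, $X=G/TU$ and $H=T\times T$. The weight $\lambda-\rho$ defines a rank one local system $\mathcal L$ on $T$. Its stabilizer is $W_\lambda$, and it is trivial along exactly the integral coroots.

In this section the coefficient field $\Bbbk$ is $\mathbb C$ or $\overline{\mathbb F}_p$, with $p$ large in terms of $\mathfrak g$. We allow any $\Bbbk$-local system $\mathcal L$ with these two properties.

Let $D$ be the $(H,\mathcal L\boxtimes\mathcal L^{-1})$-equivariant derived category of $Y$. We regard its objects as twisted $T$-equivariant complexes on $X$. The monodromic Hecke category acts on $D$ by right convolution. Write $\mathrm{IC}_w$ and $\nabla_w$ for the simple and costandard objects on Bruhat cells, with the appropriate monodromies.

We use four known facts.

**(S1)** $\operatorname{Hom}^n(B_w,B_{w'})$ is $0$ for $n<0$ and $\delta_{ww'}\Bbbk$ for $n=0$. If $sw<w$, then $R_sB_w\cong B_w$. If $sw>w$, then $B_sB_w$ is a sum of unshifted $B_y$ with $sy<y$.

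**(S2)** There is a map $B_y\to R_y$ of degree $\ell_\lambda(y)$ through which every map from a Soergel bimodule to $R_y$ factors.

**(H1)** If $m$ is minimal in $W_\lambda m$, then $\mathrm{IC}_m$ and $\mathrm{IC}_{m^{-1}}$ are clean and mutually inverse under convolution. Convolution with them takes simple and costandard objects to objects of the same kind, multiplying the indices.

**(H2)** The Soergel functor $\mathbb V$ is an $R\otimes R$-linear monoidal equivalence from Bruhat-constructible parity complexes in $D$ to Soergel bimodules for $W_\lambda$. It sends the parity sheaf indexed by $w$ to $B_w$.

Facts (S1) and (S2) are from [So1, So2], and pass to large $p$ by spreading out from $\mathbb Q$. Facts (H1) and (H2) are due to Lusztig and Yun [LY]; for arbitrary coefficient fields they are proved by Sandvik [Sa].

By parity, every map from a parity complex to a shift of $\nabla_y$ factors through the parity sheaf indexed by $y$ [JMW, §2]. Together with its dual and (S1), this shows that the parity sheaves are the $\mathrm{IC}_w$.

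Write $u=\bar um$, so that $m$ is minimal in $W_\lambda u$. Let $M_u\in D$ be the left translate of $\mathrm{IC}_{m^{-1}}$ by a representative of $u$. Put
$$\mathcal I_{u,w}=M_u*\mathrm{IC}_w .$$
This is the simple perverse sheaf attached to the $\mathfrak b_u$-orbit through the fixed point $\bar uw$.

**Proposition 3.1.** *There are $R\otimes R$-linear isomorphisms $\operatorname{Ext}^n_D(\mathcal I_i,\mathcal I_j)\cong E_n(i,j)$, compatible with composition.*

*Proof. Step 1.* Write $u'=\bar u'm'$, $y=\bar u^{-1}\bar u'$ and $v=u^{-1}u'=m^{-1}ym'$. Counting separating hyperplanes gives $\ell(v)=\ell_\lambda(y)+d(u,u')$.

The object $M_{u'}*\mathrm{IC}_{m'}$ is the skyscraper at $u'$. Let $F$ be a parity complex and put $F_1=\mathrm{IC}_{m^{-1}}*F*\mathrm{IC}_{m'}$. Translating by $u^{-1}$, and using that the cell of $v$ is an affine space, we obtain
$$\operatorname{Ext}^n(M_u*F,M_{u'})=\operatorname{Ext}^{n-\ell(v)}(F_1,\nabla_v)=\operatorname{Ext}^{n-\ell(v)}(F,\nabla_y).$$
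These groups form a free left $R$-module. As a functor of $F$, they are generated by one element of $\operatorname{Ext}^{\ell(v)}(M_u*\mathrm{IC}_y,M_{u'})$. Parity complexes have duals under convolution, so $\operatorname{Ext}^\bullet(M_u*F,M_{u'}*F')$ is also free.

*Step 2.* Let $K$ be the graded fraction field of the left copy of $R$. Tensor all Ext groups with $K$ and adjoin direct summands. By the localization theorem, restriction to the $T$-fixed points becomes fully faithful.

The only nonzero fixed-point stalk of $M_u$ is at $\bar u$, and it has rank one. Hence $M_u$ becomes, up to shift, the summand of $\mathrm{IC}_{\bar u}$ corresponding to $K\otimes_RR_{\bar u}$. Choosing such identifications gives embeddings
$$\operatorname{Ext}^\bullet(M_u*F,M_{u'}*F')\hookrightarrow K\otimes_R\operatorname{Hom}(R_{\bar u}\mathbb VF,\,R_{\bar u'}\mathbb VF'),$$
compatible with composition and convolution.

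The generator from Step 1 maps to $g(u,u')$ times the generator from (S2), for some homogeneous $g(u,u')\in K^\times$. The image is therefore
$$g(u,u')\operatorname{Hom}(R_{\bar u}\mathbb VF,\,R_{\bar u'}\mathbb VF').$$
This holds first when $F'$ is the unit, and then for all $F'$ by adjunction. The element $g(u,u')f$ has cohomological degree $\deg f+d(u,u')$.

*Step 3.* It remains to determine $g$ up to constants. Take all bimodules to be $B_{w_\lambda}$, where $w_\lambda$ is the longest element of $W_\lambda$. Since $R_xB_{w_\lambda}\cong B_{w_\lambda}$, closure under composition shows that
$$\gamma(u,u',u'')=g(u,u')\,g(u',u'')/g(u,u'')$$
lies in $R$. Its degree is $d(u,u')+d(u',u'')-d(u,u'')$. It is thus a nonzero constant whenever no non-integral hyperplane is crossed twice.

Suppose $u,u'$ are adjacent across the wall of a non-integral root $\alpha$. Convolution with $\mathrm{IC}_m$ turns $M_{u'}$ into a clean sheaf on an affine line of weight $\pm\alpha$. It turns $M_u$ into the skyscraper at the origin of that line. The composite of the Gysin and restriction maps is the Euler class, so $\gamma(u,u',u)\in\Bbbk^\times\alpha$.

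Rescale the identifications so that $g(1,u)=1$ for all $u$. Then, up to constants, $g=1$ on a step away from the chamber $1$ and on any step across an integral wall. On a step towards $1$ across a non-integral wall $\alpha$, we get $g=\alpha$. Multiplying along a minimal gallery, we may take $g(u,u')$ to be the product of the non-integral positive roots in $u\Delta^-\cap u'\Delta^+$. For this choice $\gamma=c$. ∎

Since the $\mathcal I_i$ are simple perverse sheaves, this proves the assertions about $E_{\le0}$.

**Lemma 3.2.** *Let $\psi$ be a graded $R\otimes R$-linear automorphism of $E$ fixing the objects. Then there are scalars $a_i$ such that $\psi$ acts on $E(i,j)$ by $a_j/a_i$.*

*Proof.* Put $\theta=(1,w_\lambda)$. Up to shifts, $B_{w_\lambda}=R\otimes_{R^{W_\lambda}}R$, and so $E(\theta,(u,w))=R_{\bar u}B_w$. In particular $E(\theta,-)$ is faithful. By (S1), $\psi$ acts on $E(\theta,i)$ by a scalar $a_i$. For $f\in E(i,j)$ and $g\in E(\theta,i)$ we get $a_jfg=a_i\psi(f)g$. ∎

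## 4. Theorem A for regular $\lambda$

Let $\mathcal P$ be the extension closure of the $\mathcal I_i$ in the *non-equivariant* category $\operatorname{Perv}(Y,\mathbb C)$. Localization [BB, BG] and the Riemann–Hilbert correspondence give $\mathcal{GW}_\lambda\simeq\mathcal P$, with $L(u,w)\mapsto\mathcal I_{u,w}$. Let $\mathsf A$ be the complete basic algebra of $\mathcal P$.

Choose $H\cong\mathbb G_m^r$. This gives a basis $v_a$ of $V$ and a dual basis $z_a$ of $V^*$. Let $n_a\in Z(\mathsf A)$ be the logarithm of the unipotent part of the monodromy along the $a$-th factor. Up to $\pm2\pi i$, the left and right monodromy logarithms are the nilpotent parts of the actions of $\mathfrak h$ and of the abstract Cartan subalgebra.

It therefore suffices to identify $\mathsf A$ with the completion $\widehat A$, so that $n_a=\kappa z_a$ for a constant $\kappa\ne0$.

### 4.1. A criterion for quadraticity

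**Lemma 4.1.** *Let $L_1,\dots,L_q$ be simple objects in the heart of a t-structure on a $\mathbb C$-linear triangulated category. Put $F_n=\bigoplus_{i,j}\operatorname{Hom}(L_i,L_j[n])$. Assume that $F_0=\mathbb C^q$ and that $F_1,F_2$ are finite-dimensional. Suppose a linear t-exact autoequivalence $\Phi$, with isomorphisms $\Phi L_i\cong L_i$, acts on $F_n$ by $2^n$ for $n=1,2$.*

*Then the complete basic algebra of the extension closure of the $L_i$ is the completion of $T_{F_0}(F_1^*)/(\operatorname{mult}^*F_2^*)$. The isomorphism induces the identity on $\operatorname{rad}/\operatorname{rad}^2=F_1^*$, and the grading is by eigenspaces of $\Phi$.*

*Proof.* The functor $\Phi^{\pm1}$ induces an automorphism of the algebra which fixes the vertex idempotents and acts on $\operatorname{rad}/\operatorname{rad}^2$ by $2$. It then acts on $\operatorname{rad}^n/\operatorname{rad}^{n+1}$ by $2^n$. Its eigenspaces give a grading generated in degree one.

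Minimal relations of degree $n$ correspond to classes of eigenvalue $2^n$ in the Yoneda $\operatorname{Ext}^2$. For an extension-closed abelian subcategory of a heart, this $\operatorname{Ext}^2$ injects into $F_2$ [BBD, 3.1.17]. So all minimal relations are quadratic. The quadratic relations form the annihilator of the kernel of $F_1\otimes_{F_0}F_1\to F_2$. ∎

### 4.2. Turning monodromy into arrows

The lemma does not apply to $\mathcal P$, because monodromy produces self-extensions of weight two. We therefore enlarge the space.

Let $H$ act diagonally on $Y\times\mathbb A^r$. For $J\subset\{1,\dots,r\}$, let $\mathcal C_J$ be the constant perverse sheaf on the subspace where the coordinates in $J$ vanish. Let $\mathcal P^+$ be the category of twisted *equivariant* perverse sheaves with composition factors $\mathcal I_i\boxtimes\mathcal C_J$.

By [V], unipotently monodromic perverse sheaves on $Z\times\mathbb A^1$ are diagrams $M_0\rightleftarrows M_1$ of perverse sheaves on $Z$. Their composites are nilpotent and equal the logarithm of the monodromy. Apply this in each coordinate.

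Let $\mathsf K$ be the completed algebra of the doubled $r$-cube. It is generated by vertex idempotents and commuting elements $t_a$, where $t_a$ is the sum of the arrows in direction $a$. This is the cube algebra of [GS3]. Equivariance means that the diagonal monodromy has trivial unipotent part. Hence the algebra of $\mathcal P^+$ is
$$\mathsf A^+=(\mathsf A\,\widehat\otimes\,\mathsf K)/(n_a+t_a^2),\qquad\text{and}\qquad 1_\emptyset\mathsf A^+1_\emptyset=\mathsf A.\tag{2}$$

By the Künneth formula and Proposition 3.1, the equivariant Ext algebra of the simples is
$$E^+=\bigoplus_{J,J'}E\,\Big(\prod_{a\in J'}\theta_a\Big)1_J .\tag{3}$$
Here the degree one classes $\theta_a$ are dual to the $t_a$. They anticommute with each other and with $E_1$. The Euler class computation on $\mathbb A^1$ gives $\theta_a^2=\kappa' v_a$, with $\kappa'\ne0$ independent of $a$.

### 4.3. A Frobenius for complex monodromy

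We pass to finite coefficient fields, an idea used by Drinfeld [Dr].

Fix a nonprincipal ultrafilter on the primes. The ultraproduct of the fields $\overline{\mathbb F}_p$ is algebraically closed, of characteristic zero and of cardinality $2^{\aleph_0}$. Identify it with the coefficient field $\mathbb C$. Then $\mathcal L$ is represented by local systems $\mathcal L_p$ of finite order prime to $p$. For almost all $p$, in the sense of the ultrafilter, they satisfy the hypotheses of §3.

Let $D_p^+$ be the corresponding twisted equivariant derived category of $Y\times\mathbb A^r$. Let $D^+$ be the ultraproduct of these categories: its objects are sequences, and its Hom spaces are ultraproducts. It is a $\mathbb C$-linear triangulated category with a t-structure. The sequences $(\mathcal I_i\boxtimes\mathcal C_J)_p$ are simple in its heart. Their Ext algebra is (3), by Proposition 3.1 and spreading out.

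*Their extension closure is $\mathcal P^+$.* To see this, fix a finite semialgebraic triangulation. Complexes constructible for it are bounded complexes of finitely generated projective representations of the finite poset of simplices [KS, §8.1]. Objects, morphisms and homotopies are thus given by finitely many matrix entries.

By Łoś's theorem, taking representatives of these entries embeds the non-equivariant constructible category over $\mathbb C$ fully faithfully into the ultraproduct. The embedding is triangulated. It respects stalks, costalks, tensor products and pullbacks. It therefore respects perversity, intermediate extensions and monodromy. Finally, twisted equivariant perverse sheaves form the full subcategory defined by $\mathrm{act}^*M\cong(\mathcal L\boxtimes\mathcal L^{-1})\boxtimes M$, and this condition is preserved and reflected. This proves the assertion.

For odd $p$, choose $\sigma_p\in\operatorname{Aut}(\mathbb C)$ fixing all roots of unity of order prime to $p$ and raising those of $p$-power order to the fourth power. The category $D_p^+$ is a direct summand of the equivariant category for a cover of $H$ of degree prime to $p$. It is cut out by a character of the kernel of the cover [LY, §2].

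All the varieties involved are defined over $\mathbb Q$, and $\sigma_p$ fixes that kernel. By comparison with étale sheaves, $\sigma_p$ induces a linear t-exact autoequivalence of $D_p^+$. Let $\Phi$ be the ultraproduct of these autoequivalences. It has three properties.

* It fixes each simple $\mathcal I_i\boxtimes\mathcal C_J$. Indeed, each translated Bruhat cell is defined over $\mathbb Q$ and carries at most one irreducible twisted equivariant local system.
* After replacing $\Phi$ by its inverse if necessary, it acts on $H^2_H(\mathrm{pt})=V$ by $4$.
* It multiplies each $n_a$ by $4^{\pm1}$. Indeed, unipotent monodromy is the action of $\mathbb Z_p(1)\subset\pi_1^{\text{ét}}(\mathbb G_m)$.

The same construction applies to $Y$ and to each $\mathbb A^1$, compatibly with $\boxtimes$. The automorphism $2^{-\deg}\Phi$ of $E$ is $R\otimes R$-linear. By Lemma 3.2, we can rescale the isomorphisms $\Phi\mathcal I_i\cong\mathcal I_i$ to make it the identity. On $\mathbb A^1$, the two degree one generators have eigenvalues with product $4$, and we rescale both to $2$. Then $\Phi$ acts on $E_n^+$ by $2^n$.

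### 4.4. Conclusion

Lemma 4.1 now applies to $\mathcal P^+$. Dualizing (3), the algebra $\mathsf A^+$ is generated by the arrows of $\mathsf Q$ and by elements $\tilde t_a\equiv t_a\pmod{\operatorname{rad}^2}$. The relations say that the $\tilde t_a$ commute with each other and with the arrows of $\mathsf Q$, and that
$$\operatorname{mult}^*(\xi)+\kappa'\delta_{ij}\sum_a\xi(v_a)\,\tilde t_a^{\,2}1_i=0\qquad(\xi\in E_2(i,j)^*).$$
Thus $\mathsf A^+=\widehat A\,\widehat\otimes_S\,\mathsf K$, with $z_a=-\kappa'\tilde t_a^{\,2}$. Taking the corner at $\emptyset$ and using (2), we get $\mathsf A=\widehat A$.

The elements $n_a$ and $-\tilde t_a^{\,2}$ are homogeneous of degree two and agree modulo $\operatorname{rad}^3$. They are therefore equal, and $n_a=z_a/\kappa'$. ∎

## 5. Theorem A for singular $\lambda$

Put $\widetilde U=U(\mathfrak g)\otimes_{Z(\mathfrak g)}S(\mathfrak h)$. By [BB, BG], global sections is an exact functor from monodromic $\mathcal D$-modules to $\widetilde U$-modules with generalized character $\lambda$. It has a fully faithful left adjoint $\operatorname{Loc}$. It sends $\mathcal I_{u,w}$ to $L(u,w)$ if $(u,w)\in I^0$, and to zero otherwise. By equivariance, $\operatorname{Loc}L(u,w)$ has finite length, with factors of the form $\mathcal I_{u,y}$.

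Apply §4 to the regular weight $\lambda-2\rho$, which has the same algebra $A$. It follows that the $\widetilde U$-modules with generalized character $\lambda$ lying in $\mathcal{GW}_\lambda$ are the nilpotent $C$-modules. If $\mathsf D$ is the complete basic algebra of $\mathcal{GW}_\lambda$, this means
$$\widehat C\cong\mathsf D\otimes_{(\widehat S'')^{W^0}}\widehat S''.\tag{4}$$

**Lemma 5.1.** *The algebra $C$ is generated by $S$, $C_0$, $C_1$ and the spaces $1_jC_21_i$ with $i\ne j$.*

*Proof.* Let $\bar A$ and $\bar C$ be the quotients by $S_{>0}$. A minimal generator of $\bar C$ of degree $n$ from $i$ to $j$ gives a nonsplit graded extension $N$. Its top is $L_i$ in degree $0$, and its socle is $L_j$ in degree $n$.

Suppose first that $i=(u,w)$ and $j=(u,w')$ belong to a common chamber. Then $N$ lies in category $\mathcal O$. There $\dim\operatorname{Ext}^1(L_i,L_j)=\mu(w,w')$, in singular blocks as well as regular ones. This follows from parabolic–singular duality [BGS, Theorem 1.1.3] and [So1, Theorem 11]. Since $\mu(w,w')=\dim E_1(i,j)$, the degree one generators account for all such extensions.

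Otherwise $i\neq j$. By Lemma 2.2, $i$ belongs to a chamber $u$ and $j=(u',w')$ to an adjacent chamber. We must show $n\le2$.

Let $M$ be the quotient of $\bar A1_{I^0}\otimes_{\bar C}N$ by its largest submodule killed by $1_{I^0}$. By (1), graded $\bar A$-modules are complexes of sums of objects of $E$ with differentials in $E_1$. So we may write
$$M=(M^0\to\dots\to M^n),\qquad M^0=i,\qquad \operatorname{soc}M=M^n=j .$$
Since $M/M^n$ is a quotient of $\operatorname{Loc}L_i$, all terms except the last belong to $u$.

If the wall is non-integral, then $\bar u=\bar u'$ and the last differential is a bimodule map of degree zero. It defines a chain map from $M$ to the two-term complex $(u,w')\to(u',w')$.

If the wall is integral, then $\bar u'=\bar us$ for a simple reflection $s$ of $W_\lambda$. We have $sw'>w'$, since otherwise $j$ would belong to $u$. Consider the short exact sequence, with maps of degree one,
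$$R_{\bar u}B_{w'}\to R_{\bar u}B_sB_{w'}\to R_{\bar u}R_sB_{w'} .$$
By (S1) it defines a graded $\bar A$-module, whose first two terms belong to $u$. By (S2) and adjunction, it stays exact under $\operatorname{Hom}(R_{\bar u}B_y,-)$. So the identity of $j$ extends to a chain map from $M$ to this complex.

In both cases the chain map is injective on the socle of $M$, hence injective. Thus $n\le2$. ∎

By (4), the group $W^0$ acts on $\widehat C$ with invariants $\mathsf D$. It fixes the vertex idempotents and $S'$, acts linearly on $S''$, and satisfies $\widehat C=\widehat S''\,\widehat C^{W^0}$.

We claim that this action may be assumed graded. The quiver $\mathsf Q$ is bipartite, by the parity of $\ell_\lambda(w)+d(1,u)$. So each $1_jC1_i$ lives in degrees of one parity. The action preserves the radical, and Lemma 5.1 then shows that it preserves the filtration by degree.

The action and its associated graded action therefore differ by a cocycle. This cocycle takes values in the group of $S$-linear automorphisms that fix the idempotents and have trivial associated graded. That group is pro-unipotent, and $W^0$ is finite, so the cocycle is a coboundary. This proves the claim.

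For a graded action we have $C=S''C^{W^0}$. Hence $C_1$ and the $1_jC_21_i$ with $i\ne j$ are invariant, so $A_\lambda\subset C^{W^0}$. Lemma 5.1 gives $C=S''A_\lambda$. Averaging over $W^0$ gives $C^{W^0}=A_\lambda$. Thus $\mathsf D\cong\widehat A_\lambda$, and Theorem A is proved. ∎

*Proof of Corollary C.* Parts 1 and 2 follow from the construction of the algebras, in which roots matter only up to scalars.

For part 3, the spaces $E(i,j)$ are free over the left copy of $R$, hence Cohen–Macaulay. They are finite over the right copy, hence also free over it. Forgetting right equivariance therefore gives the Ext algebra $E\otimes_R\mathbb C$, on which $\Phi$ acts by $2^{\deg}$. Lemma 4.1 applies to the left equivariant category, which is the category of weight modules. This proves quadraticity, and shows that $\operatorname{Ext}^1_{\mathcal W}=E_1$.

By Lemma 2.2 it remains to treat $(u,w)$ and $(u',w')$ with $u,u'$ adjacent and no common chamber. Across a non-integral wall, $E_1=\operatorname{Hom}^0(B_w,B_{w'})$. Across an integral wall we have $sw>w$ and $sw'>w'$. A degree one map $B_w\to R_sB_{w'}$ lifts to a degree zero map $B_w\to B_sB_{w'}$, which vanishes by (S1). ∎

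## 6. Bounded $\mathfrak{sl}_N$-modules

Let $N\ge3$; the case $N=2$ is in [GS3]. Write $\epsilon_j$ and $x_k$ for the standard coordinates in the two summands of $V$.

Consider the grid of pairs $a=(k,J)$ with $0\le k\le N$ and $J\subset\{1,\dots,N\}$. Put $\operatorname{ht}a=k-|J|$. The *neighbours* of $a$ are $(k\pm1,J)$ and $(k,J\triangle\{j\})$. Give the edge changing $j$ the label $\omega=\epsilon_j$, and the edge between $k-1$ and $k$ the label $\omega=x_k$. Call $a$ *real* if $0<k<N$ and $0<|J|<N$, and a *ghost* otherwise.

Form a quiver whose vertices are the real points and one further vertex $o$. It has:

* a pair of opposite arrows between real neighbours;
* a pair of opposite arrows between $o$ and each real $a=(k,J)$ of height $0$, with label $\omega(o,a)=\sum_{j\in J}\epsilon_j-x_1-\dots-x_k$;
* a loop of degree 2 at a real point $a$ for each ghost neighbour $c$.

Write $(acb)$ for the path $a\to c\to b$. If $c$ is a ghost, $(aca)$ denotes the corresponding loop. Let $\Lambda$ be the path algebra modulo the following relations.

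1. $(acb)+(ac'b)=0$ for each grid square with real corners and diagonals $\{a,b\}$, $\{c,c'\}$.
2. The two paths between $(k-1,J)$ and $(k+1,J)$ through $(k,J)$ are zero.
3. For $a\ne b$ of height $0$: $(aob)=\operatorname{ht}(c)\,(acb)$ for each real common neighbour $c$, and $(aob)=0$ if there is none.
4. For $c$ of height $\pm1$: $\sum_a(oac)=0=\sum_a(cao)$.
5. $\sum_c(aca)=0$, summed over all $N+2$ grid neighbours of $a$. If $\operatorname{ht}a=0$, also $(aoa)=\sum_{\operatorname{ht}c=1}(aca)$.
6. For each $z\in V^*$, the following element is central, where $c$ runs over the grid neighbours of $a$:
$$\tilde z=\sum_{a,c}z(\omega(a,c))\,(aca)+\sum_{\operatorname{ht}a=0}z(\omega(o,a))\,(oao).$$

**Theorem D.** *The block of bounded generalized weight $\mathfrak{sl}_N$-modules containing a finite-dimensional simple module is equivalent to the category of nilpotent $\Lambda$-modules.*

*Every other bounded block with regular integral central character is a block of nilpotent $e\Lambda e$-modules. Here $e$ is the sum of the vertices $(k,J)$ with $J\supset J_+$ and $J\cap J_-=\emptyset$, for suitable disjoint nonempty sets $J_\pm$.*

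*The blocks of bounded weight modules are obtained by imposing $\tilde z=0$ for $z\in\mathfrak h\oplus0$.*

*Proof.* By translation we may take $\lambda=-\rho$. The algebra we need is the quotient of $A$ by the unbounded vertices. We compute it from (1) and Proposition 3.1.

**Vertices and arrows.** The bounded simples in the principal block of $\mathcal O$ have highest weights $0$ and $y\cdot0$, where $y=s_is_{i\pm1}\cdots s_j$ is a monotone string [M, §8]. Their $W$-translates correspond to the constant sheaf $\mathcal I_o$ and the IC sheaves $\mathcal I_a$ of the varieties
$$X_a=\{F_\bullet: \text{the projection }F_k\to\mathbb C^J\text{ does not have maximal rank}\},\qquad a\text{ real}.$$
The codimension of $X_a$ is $|\operatorname{ht}a|+1$. The Bruhat intervals below the elements $y$ are Boolean, so $\mu$ is $1$ for covers and $0$ otherwise. By Corollary C, the degree one arrows are as stated.

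**Identities in $E_2$.** Write $[acb]$ for the class of a path in $E_2$. For any grid point $a$, put
$$Z_a=\{(l,F_\bullet): l\text{ is a line in }F_k\cap\mathbb C^{J^c}\}.$$
This variety is smooth or empty. Let $P_a$ be the direct image on $X$ of its constant perverse sheaf.

The fibre is $\mathbb P^{q-1}$ over a locus of codimension $q(q-\operatorname{ht}a)$. By the decomposition theorem, a non-generic stratum can contribute only if $(q-1)(q-\operatorname{ht}a-1)\le0$. Hence $P_a$ is the sum of $\mathcal I_a$ and $\max(0,\operatorname{ht}a)$ shifts of $\mathcal I_o$. Here $\mathcal I_a=0$ for ghosts.

Put $h=c_1(l^*)$. For neighbours $a,c$, one of $Z_a,Z_c$ is a divisor of class $h+\omega(a,c)$ in the other. The restriction and Gysin maps compose to this class. They commute around grid squares, by transversality. We take their IC components as degree one classes. For $a$ of height $0$ we also take pullback $\mathcal I_o\to P_a$ and pushforward $P_a\to\mathcal I_o$.

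A nonzero map $\mathcal I_a\to\mathcal I_b$ factoring through shifts of $\mathcal I_o$ has degree at least $|\operatorname{ht}a|+|\operatorname{ht}b|+2$. So in degree two the constant summands matter only when both heights are $0$. In that case, if $\operatorname{ht}c=1$, the map $Z_c\to X$ is birational, and the composite through $P_c$ is $[acb]+[aob]$.

Let paths through ghosts have class zero. We obtain the following identities.

* In a square, $[acb]=[ac'b]$ unless $a,b$ both have height $0$. In that case $[acb]+[aob]=[ac'b]$, where $\operatorname{ht}c=1$.
* $[aca]=h+\omega(a,c)$, except that $[aca]=h+\omega(a,c)-[aoa]$ when $\operatorname{ht}a=0$ and $\operatorname{ht}c=1$.
* $[oac]$ is independent of $a$. It is the IC component of pullback to $Z_c$, multiplied by $h$ if $\operatorname{ht}c=1$. Similarly $[cao]$ is independent of $a$.

We show next that there are no other linear dependences.

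**Loops.** Put $U_a=V\oplus\mathbb Ch$, with an extra summand $\mathbb C[aoa]$ in height $0$. The $N+2$ expressions for the $[aca]$ are linearly independent in $U_a$. We claim that those for ghosts span the kernel of $U_a\to E_2(a,a)$.

A fixed point of $X$ is an ordering $w$ of $\{1,\dots,N\}$, and at it $x_i=\epsilon_{w(i)}$. Put $K=w\{1,\dots,k\}$. Suppose $\operatorname{ht}a\le0$ and $K\setminus J=\{m\}$. Then $w$ is a smooth point of $X_a$, and $\mathcal I_{(k,J\cup\{m\})}$ vanishes at $w$. So $h=-\epsilon_m$ on the stalk.

Suppose that $\gamma h+\sum\alpha_j\epsilon_j+\sum\beta_ix_i$ vanishes at all these points. Permuting the first $k$ positions, or the last $N-k$, shows that the last sum is $\beta(x_1+\dots+x_k)$ for a scalar $\beta$. If $k>1$, varying $K\cap J$ gives $\beta=0$. If $|J|<N-1$, varying $m$ gives $\beta=\gamma$. The sum $\sum\alpha_j\epsilon_j$ is determined by $\beta$ and $\gamma$.

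In negative height, this bounds the dimension of the kernel by the number of ghost neighbours. Positive height is the same, with $J$ and $K$ replaced by their complements.

In height $0$ with $k\in\{1,N-1\}$, the extra summand raises the bound to two, which is the number of ghost neighbours. For $1<k<N-1$, take a fixed point with $|K\setminus J|=2$. The localized stalk has a basis given by the two fixed points of the fibre. In this basis $V$ and $h$ act diagonally, whereas all entries of $[aoa]$ are nonzero. This proves the claim.

In particular, our degree one classes are nonzero.

**Other paths.** A nonsplit extension of two IC sheaves stays nonsplit on any open set meeting both supports. So where both supports are smooth, each degree one class is a nonzero multiple of a Gysin or restriction map. A path therefore has nonzero class if its three varieties have a common smooth fixed point.

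Given a chain of proper nonempty subsets $J$, choose $m$ in none of them and $m'$ in all of them. Order the indices with $m$ first and $m'$ last, and with each $J\setminus\{m'\}$ immediately following $m$. This point is smooth on all the corresponding $X_{k,J}$.

This covers all paths $[oac]$, $[cao]$, the paths in relation 2, and the paths in real squares, except those from $(k,J\cup\{i\})$ to $(k,J\cup\{j\})$. For these, in nonzero height, use the point attached to the chain $J\subset J\cup\{i,j\}$.

Finally let $a\ne b$ have height $0$. The class $[aob]$ is integration followed by pullback, so it is nonzero at every fixed point of $X_a\cap X_b$. Such a point exists, because each divisor misses at most a third of the fixed points.

Suppose $a,b$ have two real common neighbours, $c=(k_1,J_1)$ of height $1$ and $c'=(k_2,J_2)$ of height $-1$. Then $J_1\subset J_2$. Choose $m'\in J_1$, and take an ordering that begins with $J_2\setminus\{m'\}$ and ends with $m'$. It lies in $X_c\setminus X_{c'}$, so $[aob]$ is nonzero there and $[ac'b]$ is zero. On the other hand, $[ac'b]$ is restriction to $Z_{c'}$ followed by a Gysin map, so it is nonzero at the fixed points of $X_{c'}$. The two classes are therefore independent.

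**Dualizing.** By (1), the relations between distinct vertices are the annihilators of the dependences just found. These are relations 1–4.

At a real point $a$, formula (1) gives a relation for each linear form on $U_a$ killing the ghost expressions. Adjoining one generator for each ghost, we may equivalently impose a relation for every linear form on $U_a$. The coefficients of $h$ and $[aoa]$ give relation 5. The forms on $V$ give $z1_a=\tilde z1_a$.

At $o$ we have $E_2(o,o)=V$ and $[oao]=[X_a]=\omega(o,a)$, so $z1_o=\tilde z1_o$. Eliminating the central generators $z$ leaves relation 6.

The other blocks follow from the proof of Theorem B, since localization preserves boundedness. The stabilizer of $X_{k,J}$ is the stabilizer of $\mathbb C^{J^c}$. So $e_{\epsilon_i-\epsilon_j}$ acts injectively on the corresponding simple exactly when $i\in J$ and $j\notin J$. Take $J_+$ and $J_-$ to be the sets of indices $i$ and $j$ occurring in the roots $\epsilon_i-\epsilon_j\in\Sigma$. ∎
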